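\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb{R}}

\newtheorem{pro}{Proposition}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]


\begin{document}

\subjclass[2020]{53A05, 03C64, 37E35}
\keywords{umbilic, Carath\'eodory conjecture, Loewner conjecture, o-minimal structure, half-branch}

\title{The Carath\'eodory--Loewner problem for tame surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an isolated singularity of the principal directions of a surface in $\R^3$ that is definable in an o-minimal structure. The surface is only required to be $C^1$ at $p$. We bound the index at $p$ in terms of the number of oscillations of the normal curvature. If there is an osculating sphere, meeting the surface in $N$ half-branches, the index is at most $1-N/4$. Both estimates are optimal. In particular, the conjectures of Carath\'eodory and Loewner hold for semialgebraic and subanalytic $C^2$ surfaces.
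\end{abstract}

\maketitle

\section{Introduction}

Carath\'eodory's conjecture asserts that a closed convex surface in $\R^3$ has at least two umbilics. By the Poincar\'e--Hopf theorem it follows from a local statement, Loewner's conjecture: the index of the principal directions at an isolated umbilic is at most $1$.

For real analytic surfaces this is a theorem of Hamburger \cite{Ham}. Its long proof was reworked by Bol \cite{Bol}, Klotz \cite{Klotz}, Titus \cite{Titus} and Ivanov \cite{Iva}, among others (see the survey \cite{GS}). Gutierrez, Mercuri and S\'anchez-Bringas reduced the case of smooth umbilics satisfying a non-flatness condition to the analytic one \cite{GMS}. Results under geometric hypotheses were obtained by Smyth and Xavier \cite{SX} and by Lazarovici \cite{Laz}. Fontenele and Xavier proved that the index is non-positive on a $C^2$ surface that has negative curvature outside the umbilic \cite{FX}.

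Some hypothesis is necessary. Alp\"oge recently announced $C^\infty$ counterexamples to both conjectures, and Ando and Umehara have given a simple construction of such examples \cite{AU}. Since differentiability is not enough, one wants to know which feature of analytic surfaces is responsible for Hamburger's theorem. In particular, does it hold for semialgebraic or piecewise analytic $C^2$ surfaces, which have no Taylor series at the umbilic?

We answer this question for all surfaces that are \emph{definable} in some o-minimal expansion of the real field \cite{vdD,DM}. Locally this class contains the analytic, semialgebraic and subanalytic surfaces. It also contains surfaces built from flat functions such as $e^{-1/(x^2+y^2)}$.

We allow the curvature to be discontinuous, or unbounded, at the singular point. Here a second pathology appears: Ando, Fujiyama and Umehara found surfaces that are $C^1$ at a point, smooth elsewhere, and have arbitrarily large index \cite{AFU}. Related examples are due to Bates \cite{Bates} and to Ghomi and Howard \cite{GH}. So the problem is to find an invariant that controls the index and vanishes at umbilics of class $C^2$.

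We say that $p\in\Sigma$ is a \emph{tame singularity} if, near $p$, the set $\Sigma\subset\R^3$ is a definable $C^1$ surface and $\Sigma\setminus\{p\}$ is $C^2$ and has no umbilics. Let $\ind_p\in\frac12\mathbb Z$ be the index of either principal line field, and let $\nu$ be a unit normal. Every half-branch $c$ of $\Sigma$ at $p$ (a germ of definable arc issuing from $p$) has a \emph{normal curvature}
$$
\lambda(c)=\lim_{x\to p,\ x\in c}\frac{2\langle x-p,\nu(p)\rangle}{|x-p|^2}\in[-\infty,+\infty].
$$
The \emph{oscillation number} $\omega_p$ is the largest even integer $L$ for which there are half-branches $c_1,\dots,c_L$, in cyclic order, with
$$
\lambda(c_1)<\lambda(c_2)>\lambda(c_3)<\dots<\lambda(c_L)>\lambda(c_1).
$$
We put $\omega_p=0$ if $\lambda$ is constant.

If $\lambda$ is a finite constant, the tangent sphere (or plane) of curvature $\lambda$ is called the \emph{osculating sphere}. In that case $N_p$ denotes the number of half-branches of its intersection with $\Sigma$. Those along which the two surfaces are tangent are counted twice.

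\begin{main}
Let $p$ be a tame singularity of a surface $\Sigma\subset\R^3$. Then
\begin{equation}\label{equ:osc}
\ind_p\le 1+\frac{\omega_p}{4}.
\end{equation}
If $\Sigma$ has an osculating sphere at $p$, then
\begin{equation}\label{equ:nod}
\ind_p\le 1-\frac{N_p}{4}.
\end{equation}
\end{main}

Equality occurs for every even value of $\omega_p$ and of $N_p$ (Remark \ref{rem:sharp}). An umbilic of a $C^2$ surface has an osculating sphere, so both conjectures hold for definable $C^2$ surfaces (Corollary \ref{cor:car}). Inequality \eqref{equ:nod} also sharpens Hamburger's theorem. For instance, at an analytic umbilic of index $1$ the surface must lie strictly on one side of its osculating sphere.

The proof attaches to each half-branch an integer that records its position relative to the principal directions. The index is read from the variation of this integer around $p$. Its residue modulo $4$ is known on the intersection with a tangent sphere, by the classical relation of Joachimsthal and Bonnet between geodesic torsion and the angle of two surfaces (Proposition \ref{pro:nodal}). When the integer increases through an even value, a sector of lines of curvature converges to $p$, and the Codazzi equation then tells on which side of a sphere that sector lies (Proposition \ref{pro:trap}). Sectors of principal foliations are also the main tool in \cite{Laz,FX}, and inversions are used in \cite{GH,AFU}. We do not use Hamburger's theorem.

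\section{The index and the half-branches}

Choose coordinates with $p=0$ and $\nu(p)=(0,0,1)$. Then $\Sigma$ is the graph of a definable $C^1$ function $f$ on a small disc, with $f(0)=0$ and $\nabla f(0)=0$. We identify $\Sigma$ with the disc and use polar coordinates $(r,\theta)$. The induced metric $g$ is continuous, and it is Euclidean at the origin. Brackets denote Euclidean products.

Put $W=\sqrt{1+|\nabla f|^2}$. On the punctured disc the shape operator $A=-d\nu$ satisfies
\begin{equation}\label{equ:shape}
g(Av,w)=\frac{\Hess f(v,w)}{W},\qquad d\Big(\frac{\nabla f}{W}\Big)(v)=Av .
\end{equation}
Let $k_1>k_2$ be its eigenvalues. On the universal cover of the punctured disc we fix a continuous, positively oriented, $g$-orthonormal frame $e_1,e_2$ with $Ae_i=k_ie_i$. Wherever $f$ is $C^3$, the Codazzi equation gives
\begin{equation}\label{equ:codazzi}
e_1(k_2)=(k_1-k_2)\dv e_1 .
\end{equation}
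Divergences and fluxes refer to $g$.

\begin{defi}
A \emph{half-branch} is the germ at $0$ of a definable map $c:(0,\varepsilon)\to\R^2$ with $|c(r)|=r$. We use the same name for its lifts to the universal cover. These are totally ordered by the value of $\theta$ for small $r$, and intervals such as $(a,b)$ refer to this order. We denote by $\tau$ the deck transformation $\theta\mapsto\theta+2\pi$.
\end{defi}

We need the following standard facts (see \cite{vdD} and \cite[Section 4]{DM}). A function has \emph{constant sign} if it is everywhere positive, everywhere negative or identically zero.
\begin{itemize}
\item[(O1)] For each $k\geq1$, a definable function on $(0,\varepsilon)$ is $C^k$ near $0$, and there it and its derivative have constant sign.
\item[(O2)] A definable function on an open subset of $\R^2$ is $C^k$ outside a closed definable set with empty interior. The boundary of a definable set has empty interior. A definable subset of $\R^2\setminus\{0\}$ with empty interior is, near $0$, a finite union of half-branches.
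\item[(O3)] A definable subset of $\R^2\setminus\{0\}$ that accumulates at $0$ contains a half-branch.
\item[(O4)] The restrictions of a definable function to the circles $r=\mathrm{const}$ are piecewise monotone, with a uniformly bounded number of pieces.
\end{itemize}
By (O1) the limit $\lambda(c)=\lim 2f(c(r))/r^2$ exists, and by (O4) the number $\omega_p$ is finite.

Let $\varphi$ be a continuous determination, on the cover, of the oriented $g$-angle from $\partial_r$ to $e_1$. Write a half-branch as $c(r)=ru(r)$. Each coordinate of $ru'(r)$ has a limit by (O1), and this limit is $0$ because $u$ is bounded. Hence the $g$-angle $\delta_c$ from $\partial_r$ to $c'$ tends to $0$. The angle from $c'$ to $e_1$ is
$$\varphi_c=\varphi\circ c-\delta_c .$$
The function $\sin2\varphi_c$ is definable, so it has constant sign near $0$.

\begin{defi}
The \emph{level} of $c$ is the integer
$$
m(c)=\begin{cases}2j&\text{if }\varphi_c\equiv j\pi/2\text{ near }0,\\
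2j+1&\text{if }j\pi/2<\varphi_c<(j+1)\pi/2\text{ near }0.\end{cases}
$$
\end{defi}

Since $\partial_r$ has index $1$, we have $\varphi\circ\tau=\varphi+2\pi(\ind_p-1)$. Therefore
\begin{equation}\label{equ:index}
m(\tau c)-m(c)=8(\ind_p-1).
\end{equation}

\begin{rem}\label{rem:sym}
Changing the sign of $e_1$ or the determination of $\varphi$ adds an arbitrary multiple of $4$ to all levels. Replacing $f$ by $-f$ exchanges the two principal directions. This \emph{reflection} adds $2$ to all levels and changes the sign of $\lambda$.
\end{rem}

\begin{rem}\label{rem:mob}
Let $I(x)=x/|x|^2$. For $s\in\R$ consider the M\"obius transformation
$$
\Phi_s(x)=I\Big(I(x)-\frac s2\,\nu(0)\Big)=\frac{x-\frac s2|x|^2\nu(0)}{1-sx_3+\frac{s^2}{4}|x|^2}.
$$
It is rational and tangent to the identity at $0$. If $e^u$ is its conformal factor, the principal curvatures of $\Phi_s(\Sigma)$ are
\begin{equation}\label{equ:mob}
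e^{-u}(k_i-\partial_\nu u)=(1+o(1))\,(k_i-s+o(1)),
\end{equation}
and the principal directions are the images of those of $\Sigma$. So $0$ is a tame singularity of $\Phi_s(\Sigma)$, and the half-branches correspond, with the same order and the same levels. The function $2x_3/|x|^2$ decreases by $s$ under $\Phi_s$. Thus $\lambda$ becomes $\lambda-s$, and the tangent sphere of curvature $s$ becomes the plane $x_3=0$.
\end{rem}

The function $f$ does not vanish on an open set, since there are no umbilics outside $0$. By (O2) its zero set consists of finitely many half-branches, which we call \emph{nodal}. The words ``before'' and ``after'' refer to increasing $\theta$.

\begin{pro}\label{pro:nodal}
The level of a nodal half-branch $c$ is determined modulo $4$ by the signs of $f$ in the two adjacent sectors:
$$
\begin{array}{c|cccc}
\text{signs before and after }c&(-,+)&(+,+)&(+,-)&(-,-)\\ \hline
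m(c)\bmod 4&1&2&3&0
\end{array}
$$
Moreover, $\nabla f\equiv0$ on $c$ if and only if $m(c)$ is even.
\end{pro}

\begin{proof}
Parametrize $c$ by Euclidean arc length from the origin. Let $T$ be its unit tangent and $n$ its positive Euclidean unit normal. Along $c$ we have $\nabla f=hn$, where $h\to0$ at the origin. Since $df(T)=0$, the vectors $T$ and $n$ are also $g$-orthogonal. Differentiation gives $\Hess f(T,n)=h'$.

Suppose that $h\not\equiv0$. Then $hh'>0$ near $0$ by (O1). On the other hand,
$$g(AT,n)=|n|_g\,(k_1-k_2)\sin\varphi_c\cos\varphi_c .$$
By \eqref{equ:shape}, $\sin2\varphi_c$ has the sign of $h$. This gives the first and third columns.

Suppose that $h\equiv0$. Then $AT=0$, so $T$ is principal with curvature $0$. The other principal curvature $k$ is not zero, and $\Hess f(n,n)$ has the sign of $k$. Hence $f$ has the sign of $k$ on both sides of $c$. If $k>0$ then $T=\pm e_2$, and if $k<0$ then $T=\pm e_1$. This gives the other two columns.
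\end{proof}

\section{The Loewner problem}

We now study what happens when the level increases. We first cut the disc into sectors on which all the relevant functions have constant sign.

\begin{defi}\label{def:dec}
A \emph{decomposition} of a small punctured disc is a finite family of disjoint $C^1$ half-branches, called \emph{walls}, with the following properties. The open sectors between consecutive walls are called \emph{cells}, and both are lifted to the cover.
\begin{itemize}
\item Each cell lies in a Euclidean sector of angle $\pi/12$. On each cell $f$ is $C^3$, and the functions $f$, $k_2$, $\dv e_1$, $|\sin\varphi|-\frac12$ and $\cos2\varphi$ have constant sign.
\item On each wall $c$ we have $|\delta_c|<\pi/12$, and the functions $\sin2\varphi_c$ and $\cos2\varphi$ have constant sign.
\end{itemize}
\end{defi}

The zero sets of these functions do not depend on the sign of $e_1$ and are definable. Hence decompositions exist by (O1) and (O2). After shrinking the disc, we can prescribe finitely many walls and add finitely many definable functions to the list.

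\begin{rem}
We shall apply the divergence theorem on regions
$$\rho_1\le r\le\rho_2,\qquad \theta_1(r)\le\theta\le\theta_2(r),$$
with $\rho_1>0$ and $\theta_1<\theta_2$ of class $C^1$. The vector fields will be continuous on the region and $C^1$ inside it, with divergence of constant sign. To justify this, replace $\theta_1,\theta_2$ by $\theta_1+\eta,\theta_2-\eta$ and let $\eta\to0$.
\end{rem}

\begin{pro}\label{pro:trap}
Let $a<b$ be half-branches and let $j\in\mathbb Z$.
\begin{enumerate}
\item Suppose that $m(a)\le4j\le m(b)$. Then $\inf_{(a,b)}\lambda<+\infty$. If moreover $\lambda\ge0$ on $(a,b)$, then $f>0$ on some half-branch in $(a,b)$.
\item Suppose that $m(a)\le4j+2\le m(b)$. Then $\sup_{(a,b)}\lambda>-\infty$. If moreover $\lambda\le0$ on $(a,b)$, then $f<0$ on some half-branch in $(a,b)$.
\end{enumerate}
\end{pro}

\begin{proof}
By Remark \ref{rem:sym} it suffices to prove (1) with $j=0$. Take a decomposition having $a$ and $b$ as walls. Let $\beta$ be the first wall after $a$ with $m(\beta)\ge0$, and let $\alpha$ be the wall preceding it. Then $m(\alpha)\le0\le m(\beta)$. Let $S$ be the cell between $\alpha$ and $\beta$.

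We have $\varphi<\pi/12$ on $\alpha$ and $\varphi>-\pi/12$ on $\beta$. So $\varphi$ takes on $S$ a value in $(-\pi/6,\pi/6)$, and therefore $|\varphi|<\pi/6$ on all of $S$. Consequently $\varphi_\alpha\in(-\pi/4,0]$ and $\varphi_\beta\in[0,\pi/4)$. Along each of these two walls, $e_1$ is either everywhere tangent or points everywhere strictly out of $S$.

Since $\pi/12+2\cdot\pi/6<\pi/2$ and $g$ is Euclidean at $0$, we may shrink the disc and find $c_0>0$ such that
\begin{equation}\label{equ:cone}
dr(e_1(x))\ge c_0,\qquad\langle e_1(x),e_1(y)\rangle\ge c_0\qquad(x,y\in S).
\end{equation}

\smallskip\noindent\emph{Step 1: $\dv e_1>0$ on $S$.}
The flux of $e_1$ across the arc $S\cap\{r=\rho\}$ is positive, and it tends to $0$ with $\rho$. The outward flux across the walls is non-negative. If $\dv e_1\le0$, the flux across the arc would be a non-increasing function of $\rho$, which is impossible. So $\dv e_1>0$. By \eqref{equ:codazzi}, $k_2$ increases along the trajectories of $e_1$ in $S$.

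\smallskip\noindent\emph{Step 2: every backward trajectory of $e_1$ from a point of $S$ stays in $S$ and tends to $0$.}
Such a trajectory cannot reach a wall along which $e_1$ points strictly outwards. Suppose that it reaches a tangent wall, at radius $\rho_0>0$. The trajectory and the wall bound a horn over some interval $[\rho_0,\rho_1]$. On this compact set $k_1-k_2\ge\eta$ for some $\eta>0$. The field $Y=e^{-k_2/\eta}e_1$ is tangent to both sides of the horn, and \eqref{equ:codazzi} gives
$$\dv Y=e^{-k_2/\eta}\Big(1-\frac{k_1-k_2}{\eta}\Big)\dv e_1\le0 .$$
Its flux across the arc of the horn at radius $\rho$ is thus non-increasing in $\rho$. But this flux is positive and tends to $0$ as $\rho\to\rho_0$, a contradiction.

So the trajectory stays in $S$. By \eqref{equ:cone} it tends to $0$ and has finite length. We parametrize it as $\gamma(t)$, with $\gamma'=e_1$ and $\gamma(0^+)=0$. Since $\nabla f\to0$ at the origin, \eqref{equ:shape} gives
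\begin{equation}\label{equ:height}
(f\circ\gamma)'(t)=W(\gamma(t))\int_0^t k_1(\gamma(s))\,\langle\gamma'(s),\gamma'(t)\rangle\,ds .
\end{equation}

\smallskip\noindent\emph{Step 3: if $k_2\ge0$ on $S$, then $f>0$ on $S$.}
In this case $k_1>0$. By \eqref{equ:cone} and \eqref{equ:height}, $f$ is positive along every trajectory.

\smallskip\noindent\emph{Step 4: if $k_2<0$ on $S$, then $S$ contains a half-branch with $\lambda<0$.}
Fix a compact arc $J\subset S$ of a circle $r=\mathrm{const}$, and choose $\varepsilon>0$ with $k_2\le-2\varepsilon$ on $J$. By Step 1, the same inequality holds on all the backward trajectories from $J$.

Refine the decomposition so that $k_1+\varepsilon$ has constant sign on each cell. A new wall inside $S$ is either a trajectory of the $C^1$ field $e_1|_S$, or is crossed by trajectories in one direction only. So all but finitely many of the backward trajectories from $J$ end up in a cell of the refinement, and two of them end up in the same cell $S'$.

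Let $R\subset S'$ be the region between these two, for small $r$. The forward trajectory of a point of $R$ stays between them until it meets $J$. Hence $k_2\le-2\varepsilon$ on $R$, and the flux $F(\rho)$ of $(k_2+\varepsilon)e_1$ across $R\cap\{r=\rho\}$ is negative.

We claim that $F(\rho)\to0$ as $\rho\to0$. This is clear for the term $\varepsilon e_1$. The flux form of $k_2e_1$ is
$$v\longmapsto k_2\,g(v,e_2)=g(Av,e_2),$$
and its absolute value is at most $|d\nu(v)|$. So the flux of $k_2e_1$ is bounded by the length of the image of the circle $r=\rho$ under $\nu$. This length tends to $0$, by (O4) applied to the coordinates of $\nu$ and by the continuity of $\nu$ at the origin. The claim follows.

By \eqref{equ:codazzi},
$$\dv\big((k_2+\varepsilon)e_1\big)=(k_1+\varepsilon)\dv e_1 .$$
If $k_1+\varepsilon\ge0$ on $S'$, then $F$ is non-decreasing, so $F\ge0$, which is false. Hence $k_1<-\varepsilon$ on $S'$. Along a trajectory ending in $S'$, formulas \eqref{equ:cone} and \eqref{equ:height} give, for small $t$,
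$$f(\gamma(t))\le-\tfrac12c_0\varepsilon t^2\le-\tfrac12c_0\varepsilon|\gamma(t)|^2 .$$
By (O3), $S$ contains a half-branch with $\lambda\le-c_0\varepsilon$.

\smallskip\noindent\emph{Step 5: conclusion.}
Steps 3 and 4 prove the second assertion of (1). For the first, fix a small $\rho$. By Steps 1 and 2, $k_2$ is bounded above on $S\cap\{r\le\rho\}$ by its maximum on the closure of the arc $S\cap\{r=\rho\}$, at least along the trajectories that reach this arc. Let $s$ be larger than that maximum, and consider the backward trajectories from a compact subarc.

Apply $\Phi_s$. By \eqref{equ:mob}, the smaller principal curvature of $\Phi_s(\Sigma)$ is at most a negative constant $-2\varepsilon$ on the images of these trajectories, near the origin. Take a decomposition for $\Phi_s(\Sigma)$ that has the images of $\alpha$ and $\beta$ as walls and makes $k_1+\varepsilon$ of constant sign on cells. All quantities now refer to $\Phi_s(\Sigma)$. As $\Phi_s$ is tangent to the identity, \eqref{equ:cone} still holds near $0$ on the image of $S$, with a smaller $c_0$.

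As in Step 4, two of the trajectories end up in one cell $S'$. The flux argument of Step 1, applied to the region between them, gives $\dv e_1>0$ on $S'$. The rest of Step 4 then applies without change, and yields a half-branch in the image of $S$ with negative normal curvature. On $\Sigma$ this is a half-branch in $(a,b)$ with $\lambda<s$.
\end{proof}

The next proposition shows that the level cannot climb through two consecutive even values unless the normal curvature changes.

\begin{pro}\label{pro:step}
Let $j\in\mathbb Z$ and let $a<t<b$ be half-branches with
$$m(a)\le2j,\qquad m(t)=2j+1,\qquad m(b)\ge2j+2 .$$
Suppose that $m\le2j+1$ on $(a,t)$ and $m\ge2j+1$ on $(t,b)$. Then there are $c\in(a,t)$ and $c'\in(t,b)$ such that $\lambda(c)<\lambda(c')$ if $j$ is even, and $\lambda(c)>\lambda(c')$ if $j$ is odd.
\end{pro}

\begin{proof}
By Remark \ref{rem:sym} we may assume $j=0$. If the conclusion fails, then
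$$\inf_{(a,t)}\lambda\ \ge\ \sup_{(t,b)}\lambda .$$
Both sides are finite by Proposition \ref{pro:trap}. After a transformation $\Phi_s$ we may therefore assume that $\lambda\ge0$ on $(a,t)$ and $\lambda\le0$ on $(t,b)$.

We claim that $f>0$ just before $t$. By Proposition \ref{pro:trap}(1), $f$ is positive somewhere in $(a,t)$. If it were negative just before $t$, there would be a nodal half-branch $n\in(a,t)$ of type $(+,-)$ with $f\le0$ on $(n,t)$. Since $m(n)\equiv3\pmod 4$ and $m(n)\le1$, we would have $m(n)\le-1$. This contradicts Proposition \ref{pro:trap}(1) for the pair $n<t$.

Likewise, $f<0$ just after $t$. Indeed, $f$ is negative somewhere in $(t,b)$ by Proposition \ref{pro:trap}(2). If it were positive just after $t$, there would be a nodal half-branch $n\in(t,b)$ of type $(+,-)$ with $f\ge0$ on $(t,n)$. Then $m(n)\ge3$, which contradicts Proposition \ref{pro:trap}(2) for the pair $t<n$.

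Thus $t$ is itself nodal of type $(+,-)$. Proposition \ref{pro:nodal} gives $m(t)\equiv3\pmod4$, whereas $m(t)=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We begin with \eqref{equ:osc}. The integer $L=4(\ind_p-1)$ is even, and we may assume that it is positive. We must prove $\omega_p\ge L$.

Fix a decomposition. Call a wall a \emph{$j$-wall} if $\varphi\equiv\pi/4+j\pi/2$ on it; its level is then $2j+1$. The set $\{\varphi=\pi/4+j\pi/2\}$ is a closed union of walls and cells. Since $\varphi\circ\tau=\varphi+L\pi/2$, the $j$-walls form a finite non-empty set. Let $u_j$ be the last of them. By continuity of $\varphi$ we have $u_j<u_{j+1}$, and clearly $u_{j+L}=\tau u_j$.

Consider the pairs of half-branches
$$u_{j-1}\le a<b\le u_{j+1},\qquad m(a)\le2j,\qquad m(b)\ge2j+2 .$$
One such pair is $(u_{j-1},u_{j+1})$. By continuity of $\varphi$, every such pair has a $j$-wall strictly between its members. Choose a pair $(a_j,b_j)$ for which the number of these walls is least, and let $t_j$ be one of them. We make the choices compatible with $\tau$.

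By minimality, $m\le2j+1$ on $(a_j,t_j)$ and $m\ge2j+1$ on $(t_j,b_j)$. Moreover,
$$t_{j-1}\le u_{j-1}\le a_j<t_j .$$
Since $m(t_{j+1})=2j+3$, we can apply Proposition \ref{pro:step} to the triple
$$a_j<t_j<\min(b_j,t_{j+1}).$$
We obtain $c_j\in(t_{j-1},t_j)$ and $c'_j\in(t_j,t_{j+1})$, again compatible with $\tau$, such that $\lambda(c_j)<\lambda(c'_j)$ for even $j$ and $\lambda(c_j)>\lambda(c'_j)$ for odd $j$.

Both $c'_{j-1}$ and $c_j$ lie in $(t_{j-1},t_j)$. Let $d_j$ be one of them with the smaller value of $\lambda$ if $j$ is even, and with the larger value if $j$ is odd. Then $d_0,\dots,d_{L-1}$ project to distinct half-branches in cyclic order, and
$$\lambda(d_0)<\lambda(d_1)>\dots<\lambda(d_{L-1})>\lambda(d_L)=\lambda(d_0).$$
Hence $\omega_p\ge L$.

\smallskip
We turn to \eqref{equ:nod}. By Remark \ref{rem:mob} we may assume that $\lambda\equiv0$ and that the osculating sphere is the plane $x_3=0$. Give a nodal half-branch $c$ the weight $w(c)=1$ if $m(c)$ is odd, and $w(c)=2$ if $m(c)$ is even. By Proposition \ref{pro:nodal}, $N_p$ is the sum of the weights over one turn.

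Suppose first that $N_p=0$. After a reflection, $f>0$ on the punctured disc. If $\ind_p>1$, then \eqref{equ:index} provides half-branches $a<b$ with $m(a)\le2\le m(b)$. This contradicts Proposition \ref{pro:trap}(2).

Suppose now that $N_p>0$, and let $a<b$ be consecutive nodal half-branches on the cover. We claim that
\begin{equation}\label{equ:drop}
m(a)-m(b)\ge w(a)+w(b).
\end{equation}
After a reflection, $f>0$ between $a$ and $b$. Proposition \ref{pro:nodal} gives $m(a)=4j+w(a)$ for some $j$, and $m(b)\equiv-w(b)\pmod4$. Since $m(a)\le4j+2$, Proposition \ref{pro:trap}(2) forces $m(b)<4j+2$. Hence $m(b)\le4j-w(b)$, which is \eqref{equ:drop}.

Adding \eqref{equ:drop} over one turn and using \eqref{equ:index}, we obtain $8(1-\ind_p)\ge2N_p$.
\end{proof}

\begin{cor}\label{cor:car}
Let $\Sigma$ be a $C^2$ immersed surface in $\R^3$ that is locally definable. Every isolated umbilic of $\Sigma$ has index at most $1$. If $\Sigma$ is a sphere, it has at least two umbilics. If it has exactly two, then near each of them it meets the osculating sphere only at that point.
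\end{cor}

\begin{proof}
An isolated umbilic is a tame singularity with an osculating sphere, so \eqref{equ:nod} applies. If a sphere has finitely many umbilics, their indices add up to $2$.
\end{proof}

\begin{rem}\label{rem:sharp}
Neither inequality of the Main Theorem can be improved. Put
$$P=f_{rr}-\frac{f_r}{r}-\frac{f_{\theta\theta}}{r^2},\qquad Q=2\,\partial_r\Big(\frac{f_\theta}{r}\Big).$$
The eigenvalues of $\Hess f$ differ by $|P+iQ|$, and the eigendirection of the larger one makes the angle $\frac12\arg(P+iQ)$ with $\partial_r$. Also,
$$A-\Hess f=O(|\nabla f|^2\,|\Hess f|).$$
When this error is $o(|P+iQ|)$, the origin is an isolated singularity of the principal directions. Its index is then $1+q/2$, where $q$ is the winding number of $P+iQ$ along a small circle.

For $d\ge0$ consider the polynomial $f=r^{d+4}\cos d\theta$. Then
$$P+iQ=r^{d+2}\big(((d+4)(d+2)+d^2)\cos d\theta-2id(d+3)\sin d\theta\big).$$
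So $\ind_0=1-d/2$ and $N_0=2d$, and \eqref{equ:nod} is an equality.

For $d\ge1$ consider the semialgebraic function
$$f=(r^2-r^3)\,U(\theta),\qquad U=\cos d\theta-\tfrac13\cos^3d\theta .$$
It is $C^1$, it is analytic outside the origin, and its second derivatives are bounded. The normal curvature in the direction $\theta$ is $2U(\theta)$. Since $U'=-d\sin^3d\theta$, we get $\omega_0=2d$. Here
$$P=-(1-r)U''-3rU,\qquad Q=2(1-2r)U'.$$
Fix a small $\eta>0$. Where $|\sin d\theta|\le\eta\sqrt r$ we have $|P|\ge r$, and elsewhere $|Q|\ge\eta^3r^{3/2}$. So the error, which is $O(r^2)$, is negligible.

The function $Q$ has the sign of $-\sin d\theta$, and at its zeros $P=-2r\cos d\theta$. Thus $q=d$ and $\ind_0=1+d/2$, so \eqref{equ:osc} is an equality. In particular, Loewner's bound fails for semialgebraic surfaces of class $C^{1,1}$.
\end{rem}

Ghomi and Howard reformulated Carath\'eodory's conjecture as the existence of an umbilic on entire graphs whose gradient decays faster than $1/r$ \cite{GH}. For definable graphs with a limit at infinity, no rate of decay is needed.

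\begin{cor}
Let $h:\R^2\to\R$ be a definable $C^2$ function. Suppose that, at infinity, $\nabla h$ tends to $0$ and $h$ has a limit in $[-\infty,+\infty]$. Then the graph of $h$ has an umbilic.
\end{cor}

\begin{proof}
After adding a constant to $h$, the graph misses the origin. Let $\Sigma$ be its image under $I$, together with the point $0$. Since $\nabla h\to0$, we have $h=o(r)$, and the tangent planes of $\Sigma$ tend to the horizontal plane at $0$. Near infinity, the horizontal projection $z\mapsto z/(|z|^2+h^2)$ is a one-sheeted covering of a punctured disc. Hence $\Sigma$ is a definable $C^1$ sphere.

If the graph had no umbilics, $0$ would be a tame singularity of $\Sigma$ of index $2$. But the function $2x_3/|x|^2$ on $\Sigma$ corresponds to $2h$. So $\lambda$ is constant, $\omega_0=0$, and \eqref{equ:osc} gives $\ind_0\le1$.
\end{proof}

\end{document}
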